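\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{slc}{Stable Lazard Correspondence}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
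\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}

\title{A Lazard correspondence for stable homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mod $p$ stable cohomology operations of order at most $p-2$ are governed by an explicit differential graded algebra built from formal group laws. It follows that spectra whose homotopy groups form a $p$-group of order less than $p^p$ are classified by modules over this algebra, whatever the degrees of those groups, and that the Adams spectral sequence agrees with the algebraic Novikov spectral sequence up to the page $E_{p-1}$.
\end{abstract}

\maketitle

\section{Introduction}

The Stable Homotopy Hypothesis identifies stable homotopy $n$-types with Picard $n$-categories. It was proved for $n=1$ by Johnson and Osorno \cite{JO}, for $n=2$ by Gurski, Johnson and Osorno \cite{GJO}, and for all $n$ in Tamsamani's model in \cite{MOPSV}. Much of its interest lies in the hope for a dictionary, in which the homotopy groups of a spectrum, its $k$-invariants, and the higher operations relating them are read from algebra that one can write down. Such a dictionary exists for $n=1$, and in part for $n=2$ \cite{GJOS}. For large $n$ the equivalence does not supply one, since the coherence data of a Picard $n$-category are as hard to describe as the spectrum. Here we place no bound on $n$. We work one prime at a time and bound the \emph{number} of Postnikov layers instead.

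Call a spectrum $X$ \emph{$p$-finite} if $\bigoplus_j\pi_jX$ is a finite $p$-group. Its \emph{length} is the number of nonzero groups $p^i\pi_jX/p^{i+1}\pi_jX$, so it is at most $m$ when $\bigoplus_j\pi_jX$ has order $p^m$. On the algebraic side, take the Hopf algebroid of $p$-typical formal group laws and adjoin exterior generators which kill $p,v_1,v_2,\dots$. The dual of the result is a differential graded algebra $\bA$ (Definition~\ref{defn:A}). A finite dg $\bA$-module is given by a strictly triangular matrix $\delta$ over $\bA$ with $d\delta+\delta^2=0$. It too has homotopy groups and a length (Definition~\ref{defn:ops}).

\begin{slc}
Let $p$ be an odd prime and $\ell<p$. Equivalence classes of $p$-finite spectra of length $\ell$ are in bijection with quasi-isomorphism classes of finite dg $\bA$-modules of length $\ell$, and corresponding objects have the same homotopy groups.
\end{slc}

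The name refers to Lazard's correspondence between finite $p$-groups and Lie rings of class less than $p$ \cite{Laz}. The case $\ell=1$ concerns Eilenberg--Mac~Lane spectra, and the case $\ell=2$ amounts to Milnor's description of the Steenrod algebra \cite{Milnor}. From $\ell=3$ on, operations of higher order are involved.

Our main result, Theorem~\ref{thm:main}, is this correspondence, together with an equivalence of homotopy categories when $3\ell\le p$. Combined with the Stable Homotopy Hypothesis, it classifies the Picard $n$-categories of order dividing $p^{p-1}$ for every $n$ at once. The entries of $\delta$ play the role of the $k$-invariants and the nullhomotopies of their composites.

The correspondence rests on a comparison which is not limited to $p$-finite spectra. Let $H=H\Fp$. Theorem~\ref{thm:comparison} says that the whole Adams resolution $H^{\wedge\bullet+1}$ of the sphere, viewed in any $p-2$ consecutive degrees, is an explicit cosimplicial commutative dga. The identification respects all the $E_\infty$ structure, and the number $p-2$ is optimal. There are two further consequences.
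\begin{itemize}
\item The algebra $\bA$ models all stable mod $p$ cohomology operations of order at most $p-2$ (Theorem~\ref{thm:operations}).
\item In all stems and filtrations, the Adams differentials $d_r$ of the sphere with $r\le p-2$ are the algebraic Novikov differentials (Theorem~\ref{thm:adams}).
\end{itemize}
These results say nothing at $p=2$, and at $p=3$ they give only the primary operations. We do not know whether the bounds on $\ell$ in Theorem~\ref{thm:main} are optimal.

\subsection{Higher operations and algebraicity}

Truncating the mapping spaces between mod $p$ Eilenberg--Mac~Lane spectra above degree $n$ gives a category enriched in Picard $n$-categories. It encodes the operations of order at most $n+1$, and one may ask to replace it by a category enriched in chain complexes. Three lines of earlier work come closest to ours.
\begin{enumerate}
\item Baues \cite{Baues} carried out this replacement for $n=1$, and conjectured that operations of higher order are also governed by a dga \cite{BauesConj}. At $p=2$, Nassau \cite{Nassau} found closed formulas for the secondary algebra and related them to formal groups, and Chua \cite{Chua} recast the theory using synthetic spectra. We know of no earlier explicit model beyond order two. No dga can exist for $n\ge 2p-2$ (Proposition~\ref{prop:no-dga}).
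\item Miller \cite{Miller} showed that algebraic Novikov $d_2$-differentials give Adams $d_2$-differentials, up to terms of higher filtration. Gheorghe, Wang and Xu \cite{GWX} identified the whole algebraic Novikov spectral sequence with the motivic Adams spectral sequence of the cofiber of $\tau$. Theorem~\ref{thm:adams} concerns the classical sphere and has no error terms.
\item At a fixed chromatic height, stable homotopy theory is algebraic for large $p$ \cite{Bousfield,BSS,Pst,PP}. Those results do not see $H$, which is killed by localization at every finite height.
\end{enumerate}

From the third line of work we take the use of sparseness. Our truncated Whitehead towers are the filtered form of the synthetic spectra of \cite{Syn}; compare \cite{GIKR}. Sparseness alone is not enough here, because it controls the number of exterior generators in a Milnor monomial only modulo $2p-2$. The additional observation is that, in $p-2$ consecutive degrees, the smash powers of $H$ are \emph{free} commutative $H$-algebras, on generators which involve at most one exterior class.

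\subsection{Outline}
Section~\ref{sec:top} recalls filtered spectra and the homology of extended powers. Section~\ref{sec:alg} describes the algebraic model. In Section~\ref{sec:split} we filter the smash powers of $H$ using complex cobordism, and split this filtration in a range. Section~\ref{sec:ops} applies the splitting to cohomology operations and to the Adams spectral sequence. The main theorem is proved in Section~\ref{sec:main}.

\section{Topological background}\label{sec:top}

In this section we set up the truncation functor $P_n$ in terms of which our comparisons are stated, and recall two standard results.

\begin{notn}
We fix a prime $p$ and put $q=2p-2$. We use $\infty$-categories as in \cite{HA}. We write $\Sp$ for $p$-local spectra, $\map$ for mapping spectra, and $\Map$ for mapping spaces. A commutative algebra is an $E_\infty$ algebra. Chain complexes are graded homologically, and dgas are regarded as ring spectra. We write $\cF$ for the category of nonempty finite sets. A functor on $\cF$ restricts to a cosimplicial object along $[a]\mapsto\{0,\dots,a\}$.
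\end{notn}

\subsection{Filtered spectra and Postnikov truncations}

\begin{notn}
We write $\Fil$ for filtered spectra $\cdots\to X^{t+1}\to X^t\to\cdots$ under Day convolution. The colimit $|X|$ and the associated graded $\gr X$ are symmetric monoidal functors which preserve colimits. We put $X(k)^t=X^{t-k}$, so the structure maps give $\lambda\colon X\to X(1)$. For a spectrum $Y$, we write $Y(k)$ for the filtered spectrum which is $Y$ in filtrations $t\le k$ and zero above.
\end{notn}

We give $\Fil$ the diagonal $t$-structure. Thus $X$ is connective if each $X^t$ is $t$-connective, and $(\tau_{\le n}X)^t=\tau_{\le t+n}X^t$. Connective objects are closed under tensor products. Hence connective covers are lax symmetric monoidal, and $\tau_{\le n}$ is a localization of the category of connective commutative algebras \cite[Section 2.2.1]{HA}.

\begin{defn}
For a spectrum $R$, let $WR$ be the connective cover of the constant filtered spectrum at $R$, and let $P_nR=\tau_{\le n}WR$. Thus
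\[
(WR)^t=\tau_{\ge t}R,\qquad (P_nR)^t=\tau_{[t,t+n]}R .
\]
Both functors are lax symmetric monoidal and preserve direct sums.
\end{defn}

We also use graded objects, and we call their grading the \emph{weight}. The functors $W$ and $P_n$ are applied one weight at a time. For a graded filtered spectrum $Y$, we write $Y^{u,t}$ for the part of weight $u$ and filtration $t$. We need three formal facts.
\begin{enumerate}
\item The sum over all weights is symmetric monoidal, and is left adjoint to the functor forming constant families.
\item If $N$ is a filtered commutative algebra, then the family $(N^u)_u$ is a graded commutative algebra. It has natural algebra maps to $\gr N$ and to the constant family at $|N|$.
\item Commutative algebras in graded spectra whose weight $u$ part is concentrated in degree $u$ form the ordinary category of graded-commutative rings. In this sense $\gr WR=\pi_*R$.
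\end{enumerate}

\subsection{Extended powers and spectral sequences}

\begin{lem}\label{lem:powers}
Let $p$ be odd, let $m\ge1$, and put $D_kS^m=(S^{km})_{h\Sigma_k}$. Then $H_{km+d}(D_kS^m;\Fp)=0$ for $0<d<p-2$. The groups $H_{km}(D_kS^m;\Fp)$ form the free graded-commutative $\Fp$-algebra on one generator of degree $m$.
\end{lem}
\begin{proof}
The homology of $\bigvee_kD_kS^m$ is the free graded-commutative algebra on the admissible Dyer--Lashof monomials of large enough excess, applied to the fundamental class \cite[Theorem IX.2.1]{BMMS}. Each operation occurring in such a monomial sends a class of degree $e$ to one of degree at least $pe+p-2$.
\end{proof}

\begin{lem}\label{lem:pages}
Let $R^\bullet$ be a cosimplicial commutative algebra in $\Sp$. The rings $E_2,\dots,E_{n+2}$ of its homotopy spectral sequence, and the differentials $d_2,\dots,d_{n+1}$, are determined by the cosimplicial commutative algebra $P_nR^\bullet$.
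\end{lem}
\begin{proof}
From $E_2$ on, this is the spectral sequence of the filtered algebra $F=\Tot WR^\bullet$, by d\'ecalage \cite[Proposition 6.3]{Levine}. Here $E_2^{s,t}=\pi_{t-s}(F^t/F^{t+1})$, and $d_r$ raises $t$ by $r-1$. So $d_r$ is defined by the cofiber sequences relating the quotients $F^t/F^{t+k}=\Tot(P_{k-1}R^\bullet)^t$ for $k\le r$. When $r\le n+1$, these are obtained from $P_nR^\bullet$ by truncation. The products on later pages are induced from $E_2$.
\end{proof}

\section{Differential graded algebra from formal groups}\label{sec:alg}

In this section we define the algebraic model. It is made of ordinary rings and chain complexes.

\subsection{Background about formal group laws}

We refer to \cite[Chapter 4 and Appendix A2]{Ravenel} for the following facts. Let
\[
V=\Z_{(p)}[v_1,v_2,\dots],\qquad \Gamma=V[t_1,t_2,\dots],\qquad |v_i|=|t_i|=2p^i-2,
\]
be the Hopf algebroid of $p$-typical formal group laws and strict isomorphisms. Put $v_0=p$ and $I=(v_0,v_1,\dots)$.

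\begin{notn}
For $J\in\cF$, let $\Gamma_J$ be the ring classifying $J$-tuples of $p$-typical formal group laws together with a transitive system of strict isomorphisms. Let $L_J$ be the analogous ring for arbitrary formal group laws over $\Z_{(p)}$-algebras, and write $L$ for its value at a point. We call the elements of $J$ \emph{vertices}.
\end{notn}

Both are functors of $J$, and $\Gamma_{[\bullet]}$ is the cobar complex of $\Gamma$. Each vertex $j$ gives a map $\eta_j\colon V\to\Gamma_J$, over which $\Gamma_J$ is polynomial on classes $t_i^{(k)}$ for $k\ne j$. The ideal generated by $\eta_j(I)$ does not depend on $j$. By the theorems of Quillen and Landweber, $L_J=\pi_*MU^{\wedge J}$ naturally in $J$, where $MU$ is localized at $p$. Moreover $V$ is Landweber exact, which means that $V\otimes_LL_{[1]}$ is flat over $L$ at the other vertex.

\subsection{The Koszul model}

\begin{defn}
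Let $K=V\otimes\Lambda(\sigma_0,\sigma_1,\dots)$ be the commutative dga with $|\sigma_i|=2p^i-1$ and $d\sigma_i=v_i$. For $J\in\cF$, put
\[
K_J=\Gamma_J\otimes_{V^{\otimes J}}K^{\otimes J}.
\]
We give $v_i$, $t_i$ and $\sigma_i$ the weight $2p^i-2$. Then $J\mapsto K_J$ is a functor to commutative dgas with a weight grading, and all weights are nonnegative multiples of $q$.
\end{defn}

The map $K\to\Fp$ is a quasi-isomorphism, and $K$ is semifree over $V$. Thus $K_J$ is obtained from $\Gamma_J$ by a derived base change along $V\to\Fp$ at each vertex. It is semifree over the copy of $K$ at any vertex.

\begin{lem}\label{lem:homology}
For $j\in J$, there is an isomorphism of algebras
\[
H_*K_J\cong\Fp[t_i^{(k)}]\otimes\Lambda(\sigma_i^{(k)}),\qquad k\in J\smallsetminus\{j\}.
\]
In particular, degree minus weight equals $0$ or $1$ on each generator.
\end{lem}
\begin{proof}
Base change along $K\to\Fp$ at the vertex $j$ is a quasi-isomorphism from $K_J$ to the displayed algebra. The differential of the target vanishes because $\eta_k(I)$ lies in the ideal generated by $\eta_j(I)$.
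\end{proof}

\begin{defn}\label{defn:A}
The pair $(K,K_{[1]})$ is a dg Hopf algebroid. Let
\[
\bA=\Hom_K(K_{[1]},K)
\]
be its dual dga, where $K$ acts at the vertex $0$. For a finite set $J$, an element $\varphi\in\bA$ acts by the composite
\[
K_{J\sqcup\{1\}}\longrightarrow K_{J\sqcup\{0,1\}}=K_{J\sqcup\{0\}}\otimes_KK_{[1]}\xrightarrow{1\otimes\varphi}K_{J\sqcup\{0\}}.
\]
The product of $\bA$ is composition of these operators. They are $K_J$-linear for nonempty $J$, and natural in $J$. The case $J=\emptyset$ makes $K$ a left $\bA$-module.
\end{defn}

Concretely, an element of $\bA$ is a possibly infinite $K$-linear combination of products of Quillen operations, dual to the monomials in the $t_i$, and derivations $\partial/\partial\sigma_i$.

\begin{lem}\label{lem:low}
Let $p$ be odd. The map $\bA\to\End(H)$ given by the action on $K\simeq H$ is an isomorphism on $\pi_i$ for $i\ge-2$.
\end{lem}
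\begin{proof}
The homology of $\bA$ is dual to $H_*K_{[1]}$. So in degrees $i\ge-2$ both sides are $\Fp$ for $i=0,-1$, and zero otherwise. The cycle $\partial/\partial\sigma_0$ acts on the weight zero part $\Z_{(p)}\sigma_0\to\Z_{(p)}$ of $K$ by $\sigma_0\mapsto1$. This represents the Bockstein.
\end{proof}

\section{Splitting the Novikov filtration}\label{sec:split}

In this section we compare the smash powers of $H$ with the algebras $K_J$. The goal is the following statement.

\begin{thm}\label{thm:comparison}
For $0\le n\le p-3$, there is an equivalence
\[
P_nK_J\simeq P_n(H^{\wedge J})
\]
of functors $\cF\to\CAlg(\Fil)$.
\end{thm}

\subsection{The filtration}

\begin{defn}
Using the $E_\infty$ map $MU\to H$, define $N_J$ to be the pushout of filtered commutative algebras
\[
N_J=W(MU^{\wedge J})\otimes_{(WMU)^{\otimes J}}(WH)^{\otimes J}.
\]
\end{defn}

\begin{lem}\label{lem:novikov}
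The spectrum $N_J^u$ is $u$-connective. There are equivalences $|N_J|\simeq H^{\wedge J}$ of commutative algebras, and $\gr N_J\simeq K_J$ of graded commutative algebras, both natural in $J$.
\end{lem}
\begin{proof}
Connective filtered spectra are closed under relative tensor products, which gives the first claim. Applying $|-|$ turns $(WMU)^{\otimes J}\to W(MU^{\wedge J})$ into an equivalence, which gives the second.

The algebra $\gr N_J$ is the pushout of $L_J\leftarrow L^{\otimes J}\to\Fp^{\otimes J}$, with tensor powers formed in graded spectra. Such a pushout is computed by applying $-\otimes^{\mathbb L}_L\Fp$ once at each vertex of $L_J$. Restriction to $p$-typical laws gives a natural map $L_J\to\Gamma_J$, compatible with the factorization $L\to V\to\Fp$. By Landweber exactness, applying $-\otimes_L^{\mathbb L}V$ at every vertex of $L_J$ produces no higher Tor groups. The result is $\Gamma_J$, since it represents the same functor. We may therefore replace $(L_J,L)$ by $(\Gamma_J,V)$. Finally we replace $\Fp$ by $K$, and the derived pushout maps by an equivalence to the strict one, which is $K_J$. Each of these comparison maps is natural in $J$.
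\end{proof}

\subsection{Freeness in a range}

From now on, graded objects have weights in $q\Z$.

\begin{prop}\label{prop:free}
Let $0\le n\le p-3$. Let $Y\to Y'$ be a map of connective, $n$-truncated commutative algebras in graded filtered spectra. Suppose that $Y^{u,t}\to (Y')^{u,t}$ is an equivalence whenever $t-u\in\{0,1\}$. Then
\[
\Map_{\CAlg}(P_nK_J,Y)\longrightarrow\Map_{\CAlg}(P_nK_J,Y')
\]
is an equivalence for every $J\in\cF$.
\end{prop}
\begin{proof}
Choose a vertex $j$, and let $x_\alpha$ be the generators in Lemma~\ref{lem:homology}, with degrees $m_\alpha$ and weights $u_\alpha$. Put $H(0)$ in weight zero and $S^{m_\alpha}(m_\alpha)$ in weight $u_\alpha$, and form
\[
C=H(0)\otimes\Sym\Bigl(\bigoplus_\alpha S^{m_\alpha}(m_\alpha)\Bigr).
\]
The universal properties of the two factors give
\begin{equation}\label{eq:maps}
\Map_{\CAlg}(C,Y)\simeq\Map_{\CAlg(\Sp)}(H,Y^{0,0})\times\prod_\alpha\Omega^{\infty+m_\alpha}Y^{u_\alpha,m_\alpha}.
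\end{equation}
Since $m_\alpha-u_\alpha\in\{0,1\}$, the map $Y\to Y'$ induces an equivalence on these spaces. It remains to prove that $\tau_{\le n}C\simeq P_nK_J$.

The vertex $j$ and the classes $x_\alpha$ define a map $C\to P_nK_J$. For a finitely supported family of integers $k=(k_\alpha)$ with $k_\alpha\ge0$, put
\[
X_k=H\wedge\bigwedge_\alpha D_{k_\alpha}S^{m_\alpha},\qquad M(k)=\sum_\alpha k_\alpha m_\alpha .
\]
Then $C^{u,t}$ is the sum of the $X_k$ with $\sum k_\alpha u_\alpha=u$ and $M(k)\ge t$. For such $k$ we have $t+n<M(k)+p-2$. By Lemma~\ref{lem:powers} and the K\"unneth formula, $\tau_{\le t+n}X_k$ can therefore have homotopy only in degree $M(k)$. That group is spanned by the monomial $\prod x_\alpha^{k_\alpha}$ if $M(k)\le t+n$ and no odd generator is repeated, and it is zero otherwise. So $\pi_*(\tau_{\le n}C)^{u,t}$ has as a basis the nonzero monomials of weight $u$ and of degree between $t$ and $t+n$. By Lemma~\ref{lem:homology}, these map to a basis of $\pi_*(P_nK_J)^{u,t}$.
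\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $\bar N_J$ be the graded commutative algebra $(N_J^u)_{u\in q\Z}$. By Lemma~\ref{lem:novikov} there is a natural algebra map $\bar N_J\to K_J$. Since $\gr N_J$ vanishes in weights not divisible by $q$, the fiber of this map in weight $u$ is $N_J^{u+q}$, which is $(u+q)$-connective. Consequently
\[
\rho\colon P_n\bar N_J\longrightarrow P_nK_J
\]
is an equivalence in weight $u$ and filtration $t$ whenever $t+n<u+q$. This includes the cases $t-u\in\{0,1\}$, because $n+1<q$.

By Proposition~\ref{prop:free}, the map $\rho$ induces an equivalence
\[
\Map_{\CAlg}(P_nK_J,P_n\bar N_{J'})\longrightarrow\Map_{\CAlg}(P_nK_J,P_nK_{J'})
\]
for all $J,J'\in\cF$. Spaces of natural transformations are ends of such spaces. Hence the identity of $P_nK_J$ lifts to a natural section $s$ of $\rho$.

There is also a natural algebra map from $\bar N_J$ to the constant family at $|N_J|=H^{\wedge J}$. Apply $P_n$, compose with $s$, and pass to the adjoint. We obtain a natural map of filtered commutative algebras
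\[
P_nK_J\simeq\bigoplus_uP_nK_J^u\xrightarrow{\ s\ }\bigoplus_uP_nN_J^u\longrightarrow P_n(H^{\wedge J}).
\]

To see that it is an equivalence, fix $t$ and $m$ with $t\le m\le t+n$. The section $s$ splits each map $\pi_mN_J^u\to\pi_mK_J^u$. As these maps are surjective in every degree, we have split short exact sequences
\[
0\to\pi_mN_J^{u+q}\to\pi_mN_J^u\to\pi_mK_J^u\to0 .
\]
The middle group is zero for $u>m$, and is $\pi_mH^{\wedge J}$ for $u\le0$. So the splittings sum to an isomorphism $\bigoplus_u\pi_mK_J^u\to\pi_mH^{\wedge J}$. This is the effect of our map on $\pi_m$ in filtration $t$.
\end{proof}

\subsection{The range is optimal}

\begin{prop}\label{prop:sharp}
For every prime $p$ and every $n\ge p-2$, the filtered commutative algebras $P_nK_{[1]}$ and $P_n(H\wedge H)$ are not equivalent.
\end{prop}
\begin{proof}
The lowest $p$-local homotopy group of $D_pS^1$ is $\Z/p$, in degree $2p-2$. A generator defines an operation $\psi\colon\pi_1Y^1\to\pi_{2p-2}Y^p$, natural in the filtered commutative algebra $Y$. For $Y=P_nR$ with $n\ge p-2$, this is the corresponding operation $\pi_1R\to\pi_{2p-2}R$.

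Let $R=H\wedge H$. For odd $p$, the operation is $\beta Q^1$ up to a unit, and $\beta Q^1\tau_0\ne0$ by Steinberger's calculation \cite[Theorem III.2.2]{BMMS}. For $p=2$ it is the square, and $\xi_1^2\ne0$. For $R=K_{[1]}$, on the other hand, every class of degree one comes from a map of commutative dgas $\Lambda(x)\to K_{[1]}$ with $|x|=1$. The source has no homology in degree $2p-2$, so $\psi=0$.
\end{proof}

\section{Higher operations and the Adams spectral sequence}\label{sec:ops}

In this section we derive two consequences of Theorem~\ref{thm:comparison}. The first is the input for the main theorem.

\subsection{The algebra of operations}

\begin{thm}\label{thm:operations}
For $0\le n\le p-3$, there is an equivalence of associative algebras $P_n\End(H)\simeq P_n\bA$ in $\Fil$.
\end{thm}
\begin{proof}
Let $R$ be a functor from $\cF$ to commutative algebras in $\Sp$ or in $\Fil$. Call $R$ \emph{groupoidal} if $R_J\otimes_{R_{\{j\}}}R_{J'}\to R_{J\cup J'}$ is an equivalence whenever $J\cap J'=\{j\}$. In that case $[a]\mapsto R_{[a+1]}$, with $R_{[a]}$ acting at the first $a+1$ vertices, defines an object $C_R$ of
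\[
\cQ(R)=\lim_{[a]\in\Delta}\Mod(R_{[a]}).
\]
Let $\Hom$ take values in $\Sp$ or $\Fil$, as appropriate. For $M\in\cQ(R)$, the object $\Hom(M,C_R)$ is the totalization of
\[
[a]\mapsto\Hom_{R_{[a]}}(M_{[a]},R_{[a+1]})\simeq\Hom_{R_{[a+1]}}(M_{[a+1]},R_{[a+1]}).
\]
This is the shift of a cosimplicial object, so it is split, with limit $\Hom_{R_{[0]}}(M_{[0]},R_{[0]})$. In particular,
\begin{equation}\label{eq:end}
\End(C_R)\simeq\Hom_{R_{[0]}}(R_{[1]},R_{[0]}).
\end{equation}

Both $R_J=H^{\wedge J}$ and $R_J=K_J$ are groupoidal. In the first case, the functor $X\mapsto R\wedge X$ sends $H$ to $C_R$. By \eqref{eq:end}, it induces an equivalence of algebras $\End(H)\simeq\End(C_R)$. In the second case, Definition~\ref{defn:A} gives an algebra map $\bA\to\End(C_R)$. It is an equivalence by \eqref{eq:end}, since $K_{[1]}$ is semifree over $K$.

In either case $R_{\{j\}}\simeq H$, so $R_J$ is a sum of shifts $\Sigma^mR_{\{j\}}$ as a module. It follows that $WR_J$ is the sum of the modules $\Sigma^mWR_{\{j\}}(m)$, and likewise for $P_n$. Hence $WR$ and $P_nR$ are groupoidal, and the $\Fil$-linear functors
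\[
\cQ(R)\xleftarrow{\ |-|\ }\cQ(WR)\longrightarrow\cQ(P_nR)
\]
preserve the objects $C$. They give algebra maps from $\End(C_{WR})$ to the constant filtered algebra at $\End(C_R)$, and to $\End(C_{P_nR})$.

Write $R_{[1]}\simeq\bigoplus_\alpha\Sigma^{m_\alpha}H$. By \eqref{eq:end}, the three endomorphism objects are, in filtration $t$, the products of the spectra $\Sigma^{-m_\alpha}H$ over the following indices: all $\alpha$ for $R$; those with $-m_\alpha\ge t$ for $WR$; and those with $t\le-m_\alpha\le t+n$ for $P_nR$. The two algebra maps are the evident inclusion and projection. Therefore $\End(C_{WR})\simeq W\End(C_R)$ and
\[
P_n\End(C_R)\simeq\End(C_{P_nR})
\]
as algebras. The right side depends only on the functor $P_nR$, so Theorem~\ref{thm:comparison} completes the proof.
\end{proof}

\begin{notn}\label{notn:F}
For a ring spectrum $A$, let $\cD(A)$ and $\cD_n(A)$ be the categories of right modules in $\Fil$ over $WA$ and $P_nA$. Write $X\mapsto\bar X$ for base change from the first to the second. Put $F_t=\Sigma^tWA(t)$. Then $|F_t|=\Sigma^tA$ and $F_t(k)=\Sigma^{-k}F_{t+k}$, and
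\begin{equation}\label{eq:homs}
\map(F_s,F_t)=\tau_{\ge0}\Sigma^{t-s}A,\qquad\map(\bar F_s,\bar F_t)=\tau_{[0,n]}\Sigma^{t-s}A.
\end{equation}
\end{notn}

Restricting to finite sums of the objects $\bar F_t$ gives the strictification described in the introduction.

\begin{cor}
Let $0\le n\le p-3$. After truncating mapping spaces above degree $n$, the $\infty$-category of finite sums of shifts of $H$ is equivalent to that of finite sums of shifts of the dg module $\bA$.
\end{cor}

Some bound on $n$ is necessary for any dga whatsoever.

\begin{prop}\label{prop:no-dga}
If $n\ge2p-2$, there is no dga $A$ with $P_nA\simeq P_n\End(H)$ as filtered algebras.
\end{prop}
\begin{proof}
Otherwise $\cD_n(\End(H))$ would be $H\Z$-linear, so each colimit-preserving functor from it to spectra would lift to $H\Z$-modules. Consider $X\mapsto(X\otimes_{P_n\End(H)}P_nH)^0$. It sends $\bar F_t$ to $\tau_{[0,n]}\Sigma^tH$. As $n\ge q$, it sends a suitable map $\bar F_0\to\bar F_q$ to the Steenrod operation $P^1\colon H\to\Sigma^qH$, or to $Sq^2$ if $p=2$. This operation is nonzero, whereas $\Ext^q_\Z(\Fp,\Fp)=0$.
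\end{proof}

\subsection{Adams differentials}

The algebraic Novikov spectral sequence comes from filtering the cobar complex $\Gamma_{[\bullet]}$ by powers of $I$ \cite[Section 4.4]{Ravenel}. We index it like the Adams spectral sequence. Its first page is called $E_2$, and a class of cobar degree $a$, weight $u$ and $I$-adic filtration $k$ has bidegree $(s,t)=(a+k,u+k)$. The next lemma is a form of a known identification \cite{GWX}; we give a proof for our model.

\begin{lem}\label{lem:algnov}
From $E_2$ on, the homotopy spectral sequence of $K_{[\bullet]}$ is the algebraic Novikov spectral sequence.
\end{lem}
\begin{proof}
We keep the weight grading and form totalizations one weight at a time. Consider the bicosimplicial algebra
\[
M^{a,b}=\Gamma_{[a]\sqcup[b]}\otimes_{V^{\otimes[b]}}K^{\otimes[b]}.
\]
For fixed $b$, the augmented cosimplicial object $K_{[b]}\to M^{\bullet,b}$ is split, by collapsing a vertex of $[a]$ onto a chosen vertex of $[b]$. Hence $\Tot WK_{[\bullet]}\simeq\Tot\Tot WM^{\bullet,\bullet}$.

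Now fix $a$, and put $R=\Gamma_{[a]}$ and $Q=R/I$. Then $M^{a,\bullet}$ is the derived \v Cech nerve of the $R$-algebra $M^{a,0}\simeq Q[t_1,t_2,\dots]$. The natural map $Q\to M^{a,0}$ has an $R$-algebra retraction, so it induces a cosimplicial homotopy equivalence of \v Cech nerves. The derived \v Cech nerve of $R\to Q$ is $R\otimes_VK^{\otimes_V[\bullet]}$. Its homology is the cobar complex of the exterior Hopf algebra over $Q$ on the primitive classes $\sigma_i^{(1)}-\sigma_i^{(0)}$. The cohomology of that complex is $Q[a_0,a_1,\dots]$, and $a_i$ detects $v_i$ because $d\sigma_i=v_i$.

A class of weight $u$ and polynomial degree $k$ in the $a_i$ lies in bidegree $(k,u+k)$, and so in stem $u$. Thus $\Tot WM^{a,\bullet}$ is concentrated in degree $u$ in each weight $u$ and filtration $t$. Since $\gr_IR=Q[a_0,a_1,\dots]$, its homotopy group there is the $p$-completion of the weight $u$ part of $I^{t-u}R$. Objects concentrated in one degree in each weight form an ordinary category, so this identification is multiplicative and natural in $[a]$. Therefore $\Tot WK_{[\bullet]}$ is the completed cobar complex with its $I$-adic filtration.
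\end{proof}

\begin{thm}\label{thm:adams}
Let $p$ be odd. For $2\le r\le p-1$, the $E_r$-pages of the mod $p$ Adams spectral sequence of the sphere and of the algebraic Novikov spectral sequence are isomorphic bigraded rings. The isomorphisms commute with $d_r$ for $r\le p-2$.
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:pages} with $n=p-3$ to the equivalence of Theorem~\ref{thm:comparison}, and use Lemma~\ref{lem:algnov}.
\end{proof}

\begin{rmk}
For any spectrum $X$, the cosimplicial object $P_n(H^{\wedge\bullet+1}\wedge X)$ is a module over $P_n(H^{\wedge\bullet+1})$. So Theorem~\ref{thm:comparison} turns it into a module over $P_nK_{[\bullet]}$, which for $n=p-3$ computes the Adams differentials $d_2,\dots,d_{p-2}$ of $X$. We do not claim that this module is determined by $BP_*X$.
\end{rmk}

\section{Proof of the stable Lazard correspondence}\label{sec:main}

We treat the topological and algebraic sides together. Throughout this section $p$ is odd.

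\begin{defn}\label{defn:ops}
A \emph{ring of operations} is a ring spectrum $A$ with a ring map $A\to\End(H)$ which is an isomorphism on $\pi_i$ for $i\ge-2$. Let $\cT(A)$ be the smallest stable subcategory of right $A$-modules containing $A$; we call its objects \emph{finite}. Put $UX=X\otimes_AH$. The \emph{homotopy groups} and the \emph{length} of $X\in\cT(A)$ are those of the $p$-finite spectrum $UX$.
\end{defn}

For $A=\End(H)$, the functor $U$ identifies $\cT(A)$ with the stable subcategory of spectra generated by $H$. This is the category of $p$-finite spectra. By Lemma~\ref{lem:low}, $\bA$ is also a ring of operations. The objects of $\cT(\bA)$ are the twisted complexes of \cite{BK}, that is, the matrices $\delta$ of the introduction.

\begin{thm}\label{thm:main}
Let $p$ be an odd prime.
\begin{enumerate}
\item For $\ell\le p-1$, there is a bijection, preserving homotopy groups, between equivalence classes of $p$-finite spectra of length $\ell$ and quasi-isomorphism classes of finite dg $\bA$-modules of length $\ell$.
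\item If $3\ell\le p$, the homotopy category of $p$-finite spectra of length at most $\ell$ is equivalent to that of finite dg $\bA$-modules of length at most $\ell$, compatibly with these bijections.
\end{enumerate}
\end{thm}
\begin{proof}
Let $A$ be a ring of operations. Proposition~\ref{prop:objects} below describes the objects of $\cT(A)$ with given homotopy groups, of length $\ell\le n+2$, in terms of the filtered algebra $P_nA$ alone. Proposition~\ref{prop:morphisms} does the same for their homotopy category when $3(\ell-1)\le n$. Take $n=p-3$ and apply Theorem~\ref{thm:operations}.
\end{proof}

The remaining work is a study of Postnikov towers. We fix a ring of operations $A$, and write $\cT$, $\cD$ and $\cD_n$ for the categories of Definition~\ref{defn:ops} and Notation~\ref{notn:F}.

\begin{lem}\label{lem:heart}
The category $\cT$ has a bounded $t$-structure for which $U$ is $t$-exact and identifies the heart with finite abelian $p$-groups.
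\end{lem}
\begin{proof}
Let $\mathcal H$ be the closure of $\{0,A\}$ under extensions. The fiber of $A\to\End(H)$ is $(-3)$-truncated. Hence so is the fiber of $\map(X,Y)\to\map(UX,UY)$ for $X,Y\in\mathcal H$. Thus $\mathcal H$ has no negative Ext groups, and $U$ is bijective on its $\Hom$ and $\Ext^1$ groups. By induction on order, $U$ identifies $\mathcal H$ with finite abelian $p$-groups, and every short exact sequence in $\mathcal H$ is a cofiber sequence. So $\mathcal H$ is an admissible abelian subcategory which is closed under extensions and generates $\cT$. Such a subcategory is the heart of a bounded $t$-structure \cite[1.3.13--1.3.14]{BBD}.
\end{proof}

\begin{defn}
A \emph{tower of height $\ell$} on an object $X$ is a sequence
\[
0=X_\ell\to\dots\to X_1\to X_0=X
\]
whose layers $G_a=X_a/X_{a+1}$ have the following form. In $\cT$, each $G_a$ is a finite sum of shifts of $A$. In $\cD$, it is a finite sum of objects $\Sigma^{-a}F_t$. In $\cD_n$, it is a finite sum of objects $\Sigma^{-a}\bar F_t$.

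The tower is \emph{Postnikov of type $(j_a,r_a)$} if the following conditions hold.
\begin{enumerate}
\item The layer $G_a$ is a sum of $r_a>0$ copies of $\Sigma^{j_a}A$, of $\Sigma^{-a}F_{j_a+a}$, or of $\Sigma^{-a}\bar F_{j_a+a}$, respectively.
\item We have $j_0\le j_1\le\cdots$.
\item Whenever $j_a=j_{a+1}$, the connecting map $G_a\to\Sigma G_{a+1}$, which is a matrix over $\pi_{-1}A\cong\Fp$, has rank $r_{a+1}$.
\end{enumerate}
\end{defn}

By \eqref{eq:homs}, the last condition is preserved and reflected by $|-|$ and by $X\mapsto\bar X$.

\begin{lem}\label{lem:postnikov}
Every $X\in\cT$ has a Postnikov tower, unique up to equivalence. Its type lists the degrees and dimensions of the nonzero groups $p^i\pi_jUX/p^{i+1}\pi_jUX$, in the lexicographic order of $(j,i)$. In particular, the type determines the homotopy groups up to isomorphism, and conversely.
\end{lem}
\begin{proof}
We use the $t$-structure of Lemma~\ref{lem:heart}, and write $\pi_j$ for its homotopy objects. The fibers of the maps $\tau_{\ge j}X\to\Sigma^j(\pi_j/p^i\pi_j)$, with repetitions omitted, form a tower. Between consecutive layers of the same degree, the connecting matrix is induced by multiplication by $p$, up to a unit. So the tower is Postnikov.

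In any Postnikov tower, condition (2) makes the cofiber sequences short exact on homotopy objects. By condition (3), multiplication by $p$ maps each quotient of the induced filtration of $\pi_j$ onto the next. Hence this is the $p$-adic filtration, and the type is as stated.

Let $(X_a)$ and $(X'_a)$ be two such towers on $X$, and let $b\ge a$. Then $X_b$ is $j_a$-connective and $X/X'_a$ is $j_a$-truncated, so the space of maps between them is discrete. The composite $X_b\to X\to X/X'_a$ vanishes on $\pi_{j_a}$. So the space of lifts of $X_b\to X$ to $X'_a$ is contractible. These lifts assemble to a map of towers, which is an isomorphism on homotopy objects.
\end{proof}

The next estimates are of a kind familiar from weight structures \cite{Bondarko}. Let $\cD[a,b]$ be the closure under extensions of the objects $\Sigma^iF_t$ with $a\le i\le b$.

\begin{lem}\label{lem:estimates}
Let $X\in\cD[a,b]$ and $Y\in\cD[c,d]$.
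\begin{enumerate}
\item The fiber of $\map(X,Y)\to\map(\bar X,\bar Y)$ is $(n+1+c-b)$-connective.
\item The cofiber of $\map(X,Y)\to\map(|X|,|Y|)$ is $(d-a-1)$-truncated.
\end{enumerate}
\end{lem}
\begin{proof}
Both conditions are stable under extensions in each variable. For $X=\Sigma^iF_s$ and $Y=\Sigma^kF_t$, equation \eqref{eq:homs} identifies the fiber with $\Sigma^{k-i}\tau_{\ge n+1}\Sigma^{t-s}A$ and the cofiber with $\Sigma^{k-i}\tau_{\le-1}\Sigma^{t-s}A$.
\end{proof}

\begin{lem}\label{lem:lifting}
\
\begin{enumerate}
\item The functor $|-|$ is an equivalence from towers of height $\ell$ in $\cD$ to towers of height $\ell$ in $\cT$.
\item If $\ell\le n+2$, every tower of height $\ell$ in $\cD_n$ lifts to $\cD$. If $X,Y\in\cD$ admit such towers and $\bar X\simeq\bar Y$, then $X\simeq Y$.
\end{enumerate}
\end{lem}
\begin{proof}
The mapping spectrum between two towers is a finite extension of the spectra $\map(G_a,G'_b)$ with $b\ge a$. By Lemma~\ref{lem:estimates}(2), the functor $|-|$ induces a map with $(-1)$-truncated cofiber on each of these. So it is fully faithful on towers.

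We lift towers by descending induction on $a$. The object $X_a$ is the fiber of a map $G_a\to\Sigma X_{a+1}$. The source lifts to $\cD[-a,-a]$, and by induction the target lifts to $\cD[2-\ell,-a]$. A map between these objects lifts from $\cT$ by Lemma~\ref{lem:estimates}(2). It lifts from $\cD_n$ by Lemma~\ref{lem:estimates}(1), since $n+3-\ell+a\ge0$.

For the last claim, $X$ and $Y$ lie in $\cD[1-\ell,0]$. As $n+2-\ell\ge0$, an equivalence $\bar X\to\bar Y$ lifts to a map $X\to Y$. Its cofiber $Z$ is bounded below in the diagonal $t$-structure, and $\bar Z=0$. The fiber of $WA\to P_nA$ is $1$-connective, so the lowest nonzero homotopy object of $Z$ would survive in $\bar Z$. Hence $Z=0$.
\end{proof}

\begin{prop}\label{prop:objects}
Fix a type of height $\ell\le n+2$. Equivalence classes of objects of $\cT$ of this type are in bijection with equivalence classes of objects of $\cD_n$ which admit a Postnikov tower of this type.
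\end{prop}
\begin{proof}
Given an object of $\cT$, lift its Postnikov tower to a tower on some $X\in\cD$, and take $\bar X$. This is well defined by Lemmas~\ref{lem:postnikov} and~\ref{lem:lifting}(1). It is surjective by the first statement of Lemma~\ref{lem:lifting}(2), and injective by the second.
\end{proof}

\begin{prop}\label{prop:morphisms}
Let $\ell\ge1$, put $k=\ell-1$, and suppose that $3k\le n$. The homotopy category of objects of $\cT$ of length at most $\ell$ is equivalent to the following category, compatibly with Proposition~\ref{prop:objects}.
\begin{itemize}
\item The objects are those of $\cD_n$ which admit a Postnikov tower of height at most $\ell$.
\item The morphisms from $X$ to $Y$ are the elements of $\pi_0\map(X,Y(k))$.
\item The composite of $f\colon X\to Y(k)$ and $g\colon Y\to Z(k)$ is the unique class $h\colon X\to Z(k)$ with $\lambda^kh=g(k)\circ f$.
\end{itemize}
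\end{prop}
\begin{proof}
Let $X,Y\in\cD[-k,0]$ and $k\le i\le2k$, so that $Y(i)\in\cD[-k-i,-i]$. Consider
\[
\pi_0\map(\bar X,\bar Y(i))\longleftarrow\pi_0\map(X,Y(i))\longrightarrow\pi_0\map(|X|,|Y|).
\]
The left map is bijective by Lemma~\ref{lem:estimates}(1), since $n+1-k-i\ge1$. The right map is bijective by Lemma~\ref{lem:estimates}(2), since $k-i-1\le-1$. These bijections respect composition and $\lambda$, and $|\lambda|$ is the identity. So $h$ exists, is unique, and corresponds to the composite in $\cT$. Finally, $\ell\le n+2$, so by Lemmas~\ref{lem:postnikov} and~\ref{lem:lifting} every object on either side comes from a Postnikov tower in $\cD$.
\end{proof}

\end{document}
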